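\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\dd}{\mathrm d}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{remark}{Remark}

\title{The growth rate of the number of zeros of Abelian integrals in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider the integral of a polynomial $(d-1)$-form of degree $m$ over a cycle of the hypersurface $\{H=t\}$, where $H$ is a polynomial of degree $n$ in $d\ge2$ variables. We show that it has $O(n^{2d-1}m+n^{3d})$ isolated zeros in any triangle of the $t$-plane, uniformly in the coefficients. For $m\ge n$ we construct examples whose number of zeros is of order at least $n^{2d-1}m$. This determines the order of the maximum in every dimension when $m\ge n^{d+1}$. For $d=2$, the case of the infinitesimal Hilbert sixteenth problem, the bound is $O(n^3m+n^6)$ on each period annulus.
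\end{abstract}

\maketitle

\section{Introduction}

The infinitesimal Hilbert sixteenth problem asks how many zeros an Abelian integral can have when only the degrees of the Hamiltonian and of the form are prescribed. Varchenko \cite{V} and Khovanskii \cite{Kh} proved that this number is bounded, and Petrov and Khovanskii that it grows at most linearly with the degree $m$ of the form. These results were made effective in \cite{BNY} and \cite{BD}, with constants which are iterated exponentials in the degree $n$ of the Hamiltonian. Recently Dong, Liu and Sun \cite{DLS} obtained the polynomial bound $O(n^9m+n^{12})$ for the total over all ovals of a planar Hamiltonian, where a factor $n^2$ accounts for the number of ovals. The same question makes sense for periods of hypersurfaces of any dimension. Here we find the order in $n$ of the slope of the linear estimate, for arbitrary cycles and in any number of variables.\\

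\paragraph{\bf Abelian integrals.}
Fix $d\ge2$. Let $H\in\C[x_1,\dots,x_d]$ have degree at most $n$, and let $\omega$ be a $(d-1)$-form whose coefficients are polynomials of degree at most $m$. Let $\gamma(t)$ be a continuous family of compact $(d-1)$-cycles in $\{H=t,\ \dd H\ne0\}$, where $t$ runs over a closed triangle of $\C$, possibly reduced to a segment. The associated \textit{Abelian integral} is
$$I(t)=\int_{\gamma(t)}\omega .$$
Since $H$ is a submersion near the cycles, the family extends to a neighborhood of the triangle and follows small perturbations of $H$. On this neighborhood $I$ is holomorphic and depends continuously on $(H,\omega)$. We denote by $Z_d(n,m)$ the supremum of the number of zeros of $I$ in the triangle, counted with multiplicity, over all such data with $I\not\equiv0$.\\

\paragraph{\bf Variation of Hodge structure.}
The class of $\omega$ is a section of a flat bundle, and its derivatives span a flag of osculating subbundles. The Hodge metric bounds the degrees of these subbundles. The Laplacian of the Hodge norm of their Pl\"ucker vectors is already used for this purpose in \cite{DLS}, as are the rank one of the Picard--Lefschetz singularities and the integrality of the monodromy. The passage from Wronskians to zeros comes from \cite{Vo}, \cite{KY} and \cite{NY}, and the grouping of singular points into clusters from \cite{BNY}.

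The point of our count is that each unit of degree is spent only a bounded number of times. This is delicate in the long annuli which separate clusters. There we use flags adapted to the monodromy and translated at random along its unipotent part. We change the flag only near the ends of an annulus or near a zero of the full Wronskian.\\

\paragraph{\bf Lower bounds.}
In the examples, a high power of a coordinate is evaluated at a branch point whose argument oscillates about $n^d$ times. To keep the degrees small, we place the cycles close to a monomial curve. In the plane this device is used by Lundberg \cite{L}, who obtains $cn^4$ limit cycles from integrals with a rational weight.\\

Throughout, $c$ and $C$ denote positive constants which depend only on $d$ and may change from line to line.

\begin{theorem}\label{main}
For all $d\ge2$ and $m\ge n\ge3$,
$$c\,n^{2d-1}m\ \le\ Z_d(n,m)\ \le\ C\,\big(n^{2d-1}m+n^{3d}\big).$$
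In particular $Z_d(n,m)$ has order exactly $n^{2d-1}m$ for $m\ge n^{d+1}$.
\end{theorem}

A \textit{period annulus} of a real planar Hamiltonian is a connected component of the union of its regular ovals.

\begin{corollary}\label{planar}
Let $d=2$, $m\ge n\ge 3$, and let $H,\omega$ be real. The integral of $\omega$ has at most $C(n^3m+n^6)$ isolated zeros on each period annulus, and at most $C(n^5m+n^8)$ on all of them together, counted with multiplicity.
\end{corollary}

\begin{remark}
We do not determine the order for smaller $m$. For $m=n$ the exponent remains between $2d$ and $3d$. The cycles in our examples are not real ovals, so the sharpness that we prove concerns Theorem \ref{main} and not its corollary.
\end{remark}

\section{Degree of osculating subbundles}

We set
$$\mu=2n^d,\qquad M=\mu\,(\mu+m/n),$$
so that the upper bound to be proved is $C\mu M$.

\subsection{Generic Hamiltonians}\label{generic}
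In this section $H$ is \textit{generic} in the following sense. It has degree $n$, its leading form defines a smooth hypersurface $X_\infty\subset\mathbb P^{d-1}$, and its critical points are nondegenerate with distinct non-real critical values. Let $\Sigma$ be the set of these $(n-1)^d$ values. Put $X_t=\{H=t\}$, and let $V_1$ be the flat bundle $H^{d-1}(X_t,\C)$ on $\C\setminus\Sigma$. We use the following classical facts (see \cite{AGV}, \cite{G}).

\begin{itemize}
\item[(a)] $V_1$ has rank $(n-1)^d$ and integral monodromy. It is an extension of the constant system $H^{d-2}_{\rm prim}(X_\infty)$ by $W=H^{d-1}_{\rm prim}(\overline X_t)$, which is a polarized variation of Hodge structure of weight $d-1$.
\item[(b)] The monodromy at $a\in\Sigma$ is $v\mapsto v\pm v(\sigma)\sigma^\vee$, where $\sigma$ is the vanishing cycle and $\sigma^\vee\in W$ is its class. It has order two if $d$ is odd. In a flat frame on a sector at $a$, the class of $\omega$ is a vector holomorphic at $a$ plus $g(t)\sigma^\vee$, with $g$ bounded on sectors.
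\item[(c)] The monodromy at infinity has finite order, and the periods are $O(|t|^{(m+d-1)/n})$ on sectors. Indeed, after dividing the coordinates by $t^{1/n}$ the family is smooth at $t^{-1/n}=0$.
\end{itemize}

\subsection{Hodge metric}
We normalize Poincar\'e densities $\rho$ by $\rho=(1-|z|^2)^{-1}$ on the unit disc, so that $\Delta\log\rho=4\rho^2$.

\begin{lemma}\label{metric}
There is a Hermitian metric $h$ on $V_1$ such that all local flat sections $v,v'$ satisfy
\begin{equation}\label{lip}
|\partial h(v,v')|\le C\rho\,|v||v'|,\qquad |\partial\bar\partial h(v,v')|\le C\rho^2|v||v'|,
\end{equation}
where $\rho$ is the Poincar\'e density of $\C\setminus\Sigma$.
\end{lemma}

\begin{proof}
We start with the Hodge metric $h_W$ of $W$. Let $\theta=\sum\theta_p$ be the Higgs field, with $\theta_p:E^p\to E^{p-1}$ for $1\le p\le d-1$. The flat connection is the Chern connection of $\bigoplus E^p$ plus $\theta+\theta^*$. Hence
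$$\partial h_W(v,v')=-2h_W(\theta v,v'),\qquad \partial\bar\partial h_W(v,v')=2h_W(\theta\theta^*v,v')+2h_W(\theta v,\theta v').$$
We need a bound for the operator norm of $\theta$ which does not involve the rank. It follows from Ahlfors' argument on the universal covering disc.

Put $a_p=\|\theta_p\|^2$ and $a_0=a_d=0$. At a point where $a_p>0$, take unit vectors $v\in E^p$ and $\xi\in(E^{p-1})^*$ with $|\xi(\theta_pv)|^2=a_p$. Extend them holomorphically with zero covariant derivative at this point. The function $\log\big(|\xi(\theta_pv)|^2/|\xi|^2|v|^2\big)$ touches $\log a_p$ from below. By Griffiths' curvature formula \cite{G}, its $\partial\bar\partial$ at the point is at least $2a_p-a_{p-1}-a_{p+1}$.

The functions $b_p=p(d-p)\rho^2$ satisfy $\partial\bar\partial\log b_p=2\rho^2=2b_p-b_{p-1}-b_{p+1}$. If we use the density of a slightly smaller disc, the maximum $\tau$ of the ratios $a_p/b_p$ is attained. If $\tau>0$, we get $0\ge2(\tau-1)\rho^2$ at the maximum. Thus $a_p\le b_p$, and \eqref{lip} holds on $W$.

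The extension in (a) splits near each puncture. This is clear when the local monodromy has finite order. Otherwise $\sigma^\vee\ne0$, so some $v\in W$ has $v(\sigma)\ne0$, and the invariant vectors surject onto the quotient. We can therefore choose a smooth projection $P:V_1\to W$ which is flat near all the punctures. Let $q$ be the map to the constant quotient, endowed with a flat metric, and put
$$h(v,v')=\varepsilon^2h_W(Pv,Pv')+\langle qv,qv'\rangle .$$
The derivatives of $P$ have compact support and vanish on $W$. So the terms of $\partial h$ and $\partial\bar\partial h$ in which $P$ is differentiated have compact support and are $O_H(\varepsilon)|v||v'|$. It remains to take $\varepsilon$ small.
\end{proof}

\subsection{A real local system}
Let $S=\Sigma\cup\overline\Sigma$, $U=\C\setminus S$ and $\delta(t)=\dist(t,S)$. From now on $\rho$ is the density of $U$. It is larger than the previous one, so \eqref{lip} still holds. The Schwarz lemma, Koebe's theorem and the Gauss--Bonnet formula give
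\begin{equation}\label{rho}
\rho\le1/\delta,\qquad|\nabla\log\rho|\le4/\delta,\qquad\int_U\rho^2\le C\mu .
\end{equation}

Let $V_2$ be the flat bundle whose fiber at $t$ is the conjugate of the fiber of $V_1$ at $\bar t$. Then $\Omega(t)=\big([\omega](t),\overline{[\omega](\bar t)}\big)$ is a holomorphic section of $V_1\oplus V_2$. Let $V$ be the smallest flat subbundle containing $\Omega$, and let $r\le\mu$ be its rank. The induced metric satisfies \eqref{lip}. Over $\R$, the exchange of the two factors is a flat isometric real structure on $V$, for which $\Omega$ is real.

A \textit{period} is a function $\gamma(\Omega)$, where $\gamma$ is a local flat section of $V^*$. The periods form a space of dimension $r$ which contains the Abelian integrals of $\omega$.

We will use the following solution of the Schinzel--Zassenhaus conjecture.

\begin{theorem*}[Dimitrov \cite{D}]
A nonzero algebraic integer of degree $e$ which is not a root of unity has a conjugate of modulus at least $2^{1/(4e)}$.
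\end{theorem*}

The \textit{width} of an annulus $\{r_1<|t-b|<r_2\}$ is $\log(r_2/r_1)$.

\begin{lemma}\label{monodromy}
There is $C_0\ge1$, depending only on $d$, with the following property. Around an annulus in $U$ of width at least $C_0\mu$, the eigenvalues $\lambda_1,\dots,\lambda_r$ of the monodromy of $V^*$ are roots of unity, and
$$\prod_{i<j,\ \lambda_i\ne\lambda_j}|\lambda_i-\lambda_j|\ge2^{-\mu^2}.$$
\end{lemma}

\begin{proof}
Some core circle has Poincar\'e length at most $C/(C_0\mu)$. By \eqref{lip}, the integral monodromy of $(V_1\oplus V_2)^*$ has norm less than $2^{1/(4\mu)}$ if $C_0$ is large. So its eigenvalues are roots of unity. The product of all their nonzero differences is a nonzero integer, and each factor has modulus at most $2$.
\end{proof}

\subsection{Degrees}
For $1\le k\le r$ we define
$$\Omega_k=\Omega\wedge\Omega'\wedge\dots\wedge\Omega^{(k-1)},\qquad u_k=\log|\Omega_k|,\qquad\kappa_k=\frac{|\Omega_{k-1}|\,|\Omega_{k+1}|}{|\Omega_k|^2},$$
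with $\Omega_0=1$ and $\Omega_{r+1}=0$. Where $\Omega_r\neq0$, let $e_1,\dots,e_r$ be the orthonormalization of $\Omega,\dots,\Omega^{(r-1)}$. The component of $\Omega_k'/|\Omega_k|$ orthogonal to $\Omega_k$ is
\begin{equation}\label{frenet}
\kappa_k\;e_1\wedge\dots\wedge e_{k-1}\wedge e_{k+1}.
\end{equation}
The next statement is a Pl\"ucker inequality for the $k$-th osculating subbundle.

\begin{proposition}\label{degree}
There is a subharmonic function $v_k$ on $\C$ with $v_k\le CM\log|t|+O(1)$ at infinity, such that $v_k-u_k$ is smooth and subharmonic on $U$ with gradient at most $C\mu^2/\delta$. The measure $\nu_k=\Delta v_k/2\pi$ has total mass at most $CM$. It dominates the sum of $\kappa_k^2\,\dd A/2\pi$ and the divisor of zeros of $\Omega_k$.
\end{proposition}

\begin{proof}
Take a flat frame which is orthonormal at $t_0$, and let $G(t)$ be the matrix of $h$. Change the frame by $1-(t-t_0)\partial G(t_0)$. The new matrix has zero first derivatives at $t_0$, and its $\partial\bar\partial$ has norm at most $C\rho^2$. If $F$ is the vector of new coordinates of $\Omega_k$, then at $t_0$
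$$\partial\bar\partial\log|\Omega_k|^2\ge|F\wedge F'|^2/|F|^4-Ck\rho^2 .$$
The component of $F'/|F|$ orthogonal to $F$ differs from \eqref{frenet} by a vector whose norm is the Hilbert--Schmidt norm of a block of $\partial G(t_0)$ with $k$ columns. This norm is at most $C\sqrt k\,\rho$. Hence $\Delta u_k\ge\kappa_k^2-4C_1k\rho^2$ away from the zeros of $\Omega_k$, for some constant $C_1$. We set
$$v_k=u_k+C_1k\log\rho+(C_1+2)\,k\sum_{a\in S}\log|t-a| .$$
The assertions concerning $U$ follow from this inequality and \eqref{rho}.

By \eqref{lip}, on a sector at a puncture the norms of flat sections grow at most like a power of a logarithm. By (b), the singular parts of $\Omega,\dots,\Omega^{(k-1)}$ at $a\in S$ are $O(|t-a|^{1-k})$ and lie in a fixed flat subspace of dimension at most two. So $|\Omega_k|=O(|t-a|^{-2k})$. Thus $v_k$ is bounded above near $a$ and extends subharmonically. The growth at infinity follows from (c), and it bounds the total mass.
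\end{proof}

\begin{corollary}\label{supmean}
Let $Y\subset U\cap D(b,\lambda\varrho)$ contain the circle $\{|t-b|=\varrho\}$. Assume that any two points of $Y$ are joined in $U$ by a path with $\int|\dd t|/\delta\le\lambda$. Then $\sup_Yu_k$ exceeds the mean of $u_k$ on the circle by at most $C\lambda M$.
\end{corollary}

\begin{proof}
Since $v_k$ has logarithmic growth, it is a constant plus $\int(\log|t-a|-\log^+|a|)\,\dd\nu_k(a)$. On $Y$, each function $\log|t-a|$ exceeds its mean on the circle by at most $\log(1+\lambda)$. The oscillation of $v_k-u_k$ on $Y$ is at most $C\lambda\mu^2$.
\end{proof}

\section{Counting zeros}

\subsection{Variation of the argument}
For $f\not\equiv0$ meromorphic near a compact interval $J\subset\R$, we define
$$\Var_Jf=\lim_{\varepsilon\downarrow0}\int_J\Big|\Im\frac{f'}f(x+i\varepsilon)\Big|\,\dd x .$$
This equals $\int_J|\Im f'/f|$ plus $\pi$ times the number of zeros and poles in $J$, the endpoints having weight $1/2$. It is additive in $J$, subadditive under products and quotients, and invariant under real analytic changes of parameter. Our purpose in this section is the following estimate.

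\begin{theorem}\label{variation}
For generic $H$, every nonzero period $f$ satisfies $\Var_Jf\le C\mu M$ on every compact interval $J\subset\R$.
\end{theorem}

We first recall Voorhoeve's form of Rolle's theorem (\cite{Vo}, \cite{KY}).

\begin{lemma}\label{rolle}
Let $f_1,\dots,f_r$ be linearly independent holomorphic functions near $J$, and let $W_k$ be the Wronskian of $f_1,\dots,f_k$. Every nonzero $f$ in their span satisfies $\Var_Jf\le\pi r+4\sum_k\Var_JW_k$.
\end{lemma}

\begin{proof}
Let $g$ be nonconstant. On $J+i\varepsilon$ put $\phi=\arg g$ and $\psi=\arg g'-\arg g$. Then $\phi'=|g'/g|\sin\psi$. So almost everywhere the derivative of $\dist(\psi,2\pi\mathbb Z)$ is at most $|(\arg g')'|-|\phi'|$. Integration gives $\Var_Jg\le\Var_Jg'+\pi$.

Now put $g_k=W(f_1,\dots,f_k,f)/W_{k+1}$ and $W_0=1$. We have $f=g_0W_1$, and $g_{r-1}$ is constant. Jacobi's identity reads $g_k'=g_{k+1}W_kW_{k+2}/W_{k+1}^2$. Apply the previous inequality until the first constant $g_k$ is reached.
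\end{proof}

For $f_i=\gamma_i(\Omega)$ we have $W_k=\langle\gamma_1\wedge\dots\wedge\gamma_k,\Omega_k\rangle$.

\subsection{Decomposition of the real line}

\begin{lemma}\label{clusters}
There are at most $2\mu$ disjoint annuli in $U$ with real centers such that $\int\dd t/\delta\le C\mu$ over the part of $\R$ outside them. On the annulus with center $b$ we have $\delta(t)\ge|t-b|/2$.
\end{lemma}

\begin{proof}
Let $P\subset S$ be nonempty and invariant under conjugation. Let $b_P$ be the real part of one of its points, $r_P$ its diameter, and $R_P=\dist(b_P,S\setminus P)\in[0,\infty]$. We call $P$ a \textit{cluster} if $R_P>10^4r_P$, and we then put
$$A_P=\{10r_P<|t-b_P|<R_P/10\}.$$
The bound for $\delta$ on $A_P$ is immediate. Two clusters which meet are nested, so there are at most $2\mu$ clusters. If $P\subsetneq P'$, then $R_P\le r_{P'}$ and $A_P\subset D(b_{P'},2r_{P'})$. If $P$ and $P'$ are disjoint, then $R_P,R_{P'}\le2|b_P-b_{P'}|$. So the annuli are disjoint.

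Let $t\in\R$, put $\delta=\delta(t)$, and let $a\in S$ be a nearest point. Suppose that no $a'\in S$ satisfies $10^{-4}\delta\le|a-a'|\le10^4\delta$. The conjugates of the points of $P=S\cap D(a,10^{-4}\delta)$ lie within $3\delta$ of $a$, hence in $P$. Then $P$ is a cluster and $t\in A_P$.

So outside the annuli such a point $a'$ exists. Comparison with $\C\setminus\{a,a'\}$, as in \cite{BP}, gives $\rho\ge c/\delta$ on $D(t,\delta/2)$. By Fubini's theorem the integral in the statement is at most $C\int_U\rho^2$.
\end{proof}

On each of the two real rays of an annulus we write $t=b\pm e^w$. The \textit{depth} of $w$ is its distance to the boundary of the corresponding vertical strip. In this coordinate the Poincar\'e density is at most the inverse of the depth.

\subsection{Discs}

\begin{lemma}\label{disc}
Let $t_0\in\R$, $\varrho=\delta(t_0)/10$, $J=[t_0-\varrho,t_0+\varrho]$ and $D=\overline D(t_0,4\varrho)$. Every nonzero period satisfies $\Var_Jf\le C\big(\mu+\sum_k\nu_k(D)\big)$.
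\end{lemma}

\begin{proof}
By \eqref{lip}, on $D$ the metric $h$ is within a factor $C$ of the flat metric $h(t_0)$. The number $\kappa_k$ is a ratio of two distances from a vector to a subspace of $V$. So it changes by a bounded factor, independent of $k$, if we use the flat metric, and we do so.

Write $\Omega_k=pF$, where $p$ is a real polynomial of degree at most $\nu_k(D)$, and $F$ is real on $J$ and has no zero on $D$. Let $\gamma_1,\dots,\gamma_r$ be independent standard complex Gaussian covectors. By \eqref{frenet}, the logarithmic derivative of $W_k/p$ is
$$\langle F',F\rangle/|F|^2+\kappa_k\,\xi'/\xi .$$
Here $\xi$ and $\xi'$ are independent complex Gaussians of equal variance, conditionally on the values $\gamma_i(e_j)$ with $j<k$. The first term is real on $J$, and $\E|\xi'/\xi|=\pi/2$. Fatou's lemma gives
$$\E\Var_JW_k\le\pi\nu_k(D)+\frac\pi2\int_J\kappa_k .$$

Let $a$ be a standard real Gaussian covector on $\Lambda^kV$. By Crofton's formula \cite{EK}, $\frac1\pi\int_J\kappa_k$ is the expected number of zeros of $a(F)$ in $J$. We have $\E\log|a(F)|\le\log|F|$ everywhere, and $\E\log|a(F)|\ge\log|F|-C$ on $J$. For $x\in J$, Jensen's formula on $D(x,3\varrho)$ and the identity $\Delta\log|F|=2\kappa_k^2$ now give
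$$\int_J\kappa_k\le C+C\int_D\log^+\frac{3\varrho}{|t-x|}\,\kappa_k^2\,\dd A .$$
Averaging over $x$ bounds this by $C(1+\nu_k(D))$. Lemma \ref{rolle} concludes.
\end{proof}

\subsection{Annuli}
We write $w=x+iy$.

\begin{lemma}\label{cylinder}
Let $\ell\ge1$. Let $F$ be holomorphic near the strip $|x|\le4\ell$, with $|F|$ invariant under $w\mapsto w+2\pi i$. Suppose that $q=L(x)-\log|F|$ is nonnegative for some affine function $L$, and that $q(w_0)\le B$ at a point with $\Re w_0=0$. Then on every horizontal line without zeros of $F$,
$$\int_{-\ell}^{\ell}|\Im F'/F|\,\dd x\le CB/\ell .$$
\end{lemma}

\begin{proof}
The function $q$ is superharmonic, so its mean $\bar q(x)$ over a period is concave. The mean of $q$ on $D(w_0,4)$ is at most $B$, and this disc contains a full period above $[-1,1]$. Hence $\bar q\le CB$ at some point of $[-1,1]$. Since $\bar q$ is concave and nonnegative, $\bar q\le CB$ on $[-4\ell,4\ell]$. Its slopes on $[-3\ell,3\ell]$ are therefore $O(B/\ell)$. So $F$ has at most $CB/\ell$ zeros $a_j$ modulo $2\pi i$ in $|x|\le3\ell$.

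The function $g=\log|F|-\sum_j\log|e^w-e^{a_j}|$ is harmonic and periodic in $|x|<3\ell$. Its nonconstant Fourier coefficients on $x=\pm2\ell$ are $O(B)$. Thus $|\partial_yg|\le CBe^{-\ell}$ for $|x|\le\ell$. Finally $\Im F'/F=-\partial_y\log|F|$, and the argument of each factor $e^w-e^{a_j}$ varies by at most $\pi$ on a horizontal line.
\end{proof}

\begin{lemma}\label{annulus}
In an annulus of Lemma \ref{clusters}, let $x_0\in\R$ have depth $10\ell$, where $\ell\ge C_0\mu$. Put $J=[x_0-\ell,x_0+\ell]$, and let $A'$ be the annulus $\{|x-x_0|\le4\ell\}$. Every nonzero period satisfies
$$\Var_Jf\le C\Big(\mu+\sum_k\nu_k(A')+M\,\frac\mu\ell\log\frac{2\ell}\mu\Big).$$
\end{lemma}

\begin{proof}
Put $E=M\log(2\ell/\mu)$, and let $\bar u_k(x)$ be the mean of $u_k$ on a circle. Choose $w_0=x_0+iy_0$ with $|y_0|\le\pi$ such that
\begin{equation}\label{base}
\sum_ku_k(w_0)\ge\sum_k\bar u_k(x_0).
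\end{equation}
Let $T$ be the monodromy of $V^*$ at $w_0$ under $w\mapsto w+2\pi i$, and let $e^{2\pi i\mathcal N}$ be its unipotent part. By \eqref{lip} we have $\|T^j\|\le e^{C|j|/\ell}$. Also the norm of a flat section varies by a bounded factor on the rectangle $|x-x_0|\le4\ell$, $|y|\le\pi$.\\

\noindent\textit{Choice of a flag.}
Let $\gamma_1,\dots,\gamma_r$ be the union of orthonormal bases of the generalized eigenspaces $U_1,U_2,\dots$ of $T$. Its volume is the product of the Jacobians of the maps $U_i\to V^*/U_{<i}$, where $U_{<i}=U_1+\dots+U_{i-1}$.

Let $\chi$ be the characteristic polynomial of $T$ on $U_{<i}$. The operator $\chi(T)$ factors through $V^*/U_{<i}$ and has norm at most $C^{\dim U_{<i}}$. Its determinant on $U_i$ is the product of the differences between the eigenvalues on $U_i$ and those on $U_{<i}$. By Lemma \ref{monodromy}, the volume is therefore at least $e^{-C\mu^2}$.

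The entries of the matrix $(\gamma_i(e_j))$ at $w_0$ have modulus at most one. Expanding repeatedly along the last column, we can order the $\gamma_i$ so that all leading minors have modulus at least $e^{-C\mu^2}/r!$. We then define
$$F_k(w,\zeta)=\big\langle e^{(\zeta-w)\mathcal N}\gamma_1\wedge\dots\wedge e^{(\zeta-w)\mathcal N}\gamma_k,\ \Omega_k(w)\big\rangle .$$
This is a polynomial of degree at most $\mu^2$ in $\zeta$. It is multiplied by a root of unity under $w\mapsto w+2\pi i$, and
\begin{equation}\label{lower}
\log|F_k(w_0,w_0)|\ge u_k(w_0)-C\mu^2 .
\end{equation}

\noindent\textit{Upper bound.}
Let $\lambda$ be the eigenvalue attached to $\gamma_i$. Then $\lambda^{-j}T^j\gamma_i=e^{2\pi ij\mathcal N}\gamma_i$ is a polynomial in $j$ of degree less than $\mu$. Its norm is at most $e^{C\mu}$ at $j=0,[\ell],\dots,(\mu-1)[\ell]$. By Lagrange interpolation,
$$|e^{z\mathcal N}\gamma_i|\le(C\ell/\mu)^{\mu}\qquad\text{for }|z|\le3\ell^2 .$$
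So $\log|F_k|\le u_k(w)+CE$ on the rectangle, for all $\zeta$ in $D=D(w_0,2\ell^2)$.

Let $L_k$ be the affine function equal to $\bar u_k$ at $x_0\pm4\ell$. Corollary \ref{supmean} on the two boundary circles and the maximum principle give $\log|F_k|\le L_k(x)+C_2E$ on $A'\times D$, for some constant $C_2$. Since $v_k-u_k$ is subharmonic, we also have $L_k(x_0)\le\bar u_k(x_0)+2\ell\,\nu_k(A')$.

The function $B_k(\zeta)=L_k(x_0)+C_2E-\log|F_k(w_0,\zeta)|$ is nonnegative and superharmonic on $D$. By \eqref{lower}, its mean on $D$ satisfies
\begin{equation}\label{meanB}
\bar B_k\le2\ell\,\nu_k(A')+CE+\bar u_k(x_0)-u_k(w_0).
\end{equation}

\noindent\textit{Averaging.}
Take $\zeta_0$ uniformly at random in $D(0,\ell^2)$. The flat basis $(e^{\zeta_0\mathcal N}\gamma_i)$ has Wronskians $W_k(w)=F_k(w,\zeta_0+w)$.

Fix $w\in J+i\varepsilon$. The density of $\zeta=\zeta_0+w$ is at most four times the uniform density on $D$. The bound on the degree in $\zeta$ gives $\E|\partial_\zeta F_k/F_k|\le2\mu^2/\ell^2$. To the term $\partial_wF_k/F_k$ we apply Lemma \ref{cylinder} for each fixed $\zeta\in D$. For almost every $\varepsilon$, the line contains no zero for almost every $\zeta$. With Fatou's lemma we obtain
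$$\E\Var_JW_k\le C\bar B_k/\ell+4\mu^2/\ell .$$
Sum over $k$, use \eqref{base} and \eqref{meanB}, and apply Lemma \ref{rolle}.
\end{proof}

\subsection{Annuli without zeros of the Wronskian}
The widths of the annuli are not bounded, so Lemma \ref{annulus} cannot be used everywhere. In the coordinate $w$, the periods are the solutions of an equation
\begin{equation}\label{ode}
f^{(r)}+a_1f^{(r-1)}+\dots+a_rf=0 .
\end{equation}
Its coefficients are $2\pi i$-periodic, real on $\R$, and holomorphic away from the zeros of $\Omega_r$.

\begin{lemma}\label{slope}
If $w$ has depth at least $20$ and $\Omega_r$ has no zero in $D(w,10)$, then $|a_j(w)|\le K^j$ for all $j$, where $K=M^C$.
\end{lemma}

\begin{proof}
Apply Corollary \ref{supmean} to the image of $D(w,9)$ and to the circle of radius $|t-b|/10$ around $t=t(w)$, and sum over $k$. We find $w_0\in D(w,1)$ such that $u_k\le u_k(w_0)+C\mu M$ on $D(w_0,8)$ for every $k$. Take the flat basis dual to $(e_j(w_0))$, and compute its Wronskians with respect to $w$. They satisfy
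$$\log|W_k|\le\log|W_k(w_0)|+B\quad\text{on }D(w_0,8),\qquad B=C\mu M .$$
By Jensen's formula and the Borel--Carath\'eodory inequality, $W_k$ has $O(B)$ zeros $z$ in $D(w_0,6)$, and $W_k'/W_k=\sum_z(\,\cdot-z)^{-1}+O(B)$ on $D(w_0,4)$.

Some circle centered at $w_0$, with radius in $[2,3]$, stays at distance $2\eta$ from all these zeros, where $\eta=c/(\mu B)$. On its $\eta$-neighborhood the functions $g_k=(\log(W_k/W_{k-1}))'$ are $O(B/\eta)$.

The operator in \eqref{ode} is $(\partial-g_r)\cdots(\partial-g_1)$. Hence $a_j$ is a sum of at most $r^{2j}$ products $\pm\prod g_k^{(i)}$ with $\sum(i+1)=j$. Cauchy's inequalities give $|a_j|\le(Cr^3B/\eta)^j$ on the circle, and the maximum principle gives the same bound at $w$.
\end{proof}

The next lemma is a quantitative form of Levinson's asymptotic integration \cite{Le}.

\begin{lemma}\label{euler}
Let $K\ge r$. Suppose that the $a_j$ are holomorphic and satisfy $|a_j|\le K^j$ on $0\le x\le L$, and that the eigenvalues of the monodromy have modulus one. There is $\Lambda=CK^3$ such that, if $L>2\Lambda$, every nonzero solution satisfies $\Var_{[\Lambda,L-\Lambda]}f\le2\pi r$.
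\end{lemma}

\begin{proof}
By symmetry it is enough to obtain the bound $\pi r$ on $[\Lambda,L/2]$. Let $c_j\in\R$ be the constant Fourier coefficient of $a_j$. Then $|a_j-c_j|\le4K^je^{-x}$ for $1\le x\le L/2$.

In the variables $f^{(j)}/K^j$, the equation with coefficients $c_j$ has a matrix $A$ of norm at most $2K^2$. By Gronwall's lemma, the monodromy $T$ of \eqref{ode} along $x=L/2$ satisfies $\|T-e^{2\pi iA}\|\le e^{CK^2-L/2}$. So an eigenvalue $\lambda$ of $A$ satisfies $|\det(T-e^{2\pi i\lambda})|\le e^{CrK^2-L/2}$. The hypothesis on $T$ now gives $|\Im\lambda|\le e^{CK^2-L/2r}$.

Let $\lambda_1\le\dots\le\lambda_r$ be the real parts of the eigenvalues of $A$. Put $y_1=f$ and $y_{i+1}=2r^2(y_i'-\lambda_iy_i)$. On $[\Lambda,L/2]$ the equation becomes a real system
$$Y'=\big(\operatorname{diag}(\lambda_i)+N+R(x)\big)Y .$$
Here $N$ is constant and strictly upper triangular, $\|N\|\le1/(2r^2)$, and
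$$\|R(x)\|\le e^{CK^2-x/r}\le\frac{e^{-(x-\Lambda)/r}}{10r^2}$$
if the constant in $\Lambda$ is large.

Let $Y_1,\dots,Y_r$ be the solutions equal to the standard basis at $L/2$. Put
$$p(x)=e^{-(\lambda_1+\dots+\lambda_k)(x-L/2)}\,Y_1\wedge\dots\wedge Y_k,\qquad p_0=p(L/2).$$
Then $p'=(D_k+N_k+R_k)p$, where $N_k$ and $R_k$ are the induced derivations and $D_k$ is diagonal with nonnegative entries. Moreover $(D_k+N_k)p_0=0$. Thus
$$p(x)=p_0-\int_x^{L/2}e^{-(u-x)(D_k+N_k)}R_k(u)\,p(u)\,\dd u .$$
The exponential has norm at most $e^{(u-x)/2r}$. We get $|p-p_0|\le\frac15\sup|p|$, and hence $|p-p_0|\le\frac14$.

Up to a nonvanishing real factor, the coordinate of $p$ along $p_0$ is the Wronskian of the first components of $Y_1,\dots,Y_k$. These Wronskians are therefore real and have no zeros, so their variation vanishes. Lemma \ref{rolle} concludes.
\end{proof}

\subsection{Proof of the upper bounds}

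\begin{proof}[Proof of Theorem \ref{variation}]
Call a real point \textit{deep} if it lies in an annulus of Lemma \ref{clusters} at depth at least $20C_0\mu$. The other points form $O(\mu)$ intervals, over which $\int\dd t/\delta\le C\mu^2$. Cover them by $O(\mu^2)$ intervals as in Lemma \ref{disc}, with disjoint interiors. The corresponding discs have bounded overlap. By Proposition \ref{degree}, these intervals contribute at most $C(\mu^3+\mu M)\le C\mu M$.

Cover the deep points of each ray by consecutive intervals as in Lemma \ref{annulus}. The corresponding annuli $A'$ have bounded overlap, and on each ray boundedly many intervals have $\ell$ in a given dyadic range. Take $K\ge\mu$ from Lemma \ref{slope} and $\Lambda\ge20$ from Lemma \ref{euler}, so that $\log\Lambda\le C\log M$. Call an interval \textit{quiet} if $\ell\ge\Lambda$ and $\Omega_r$ has no zero in $A'$.

Since $\Omega_r$ has at most $CM$ zeros, the number of intervals which are not quiet is at most $C\mu\log M+CM\le CM$. We apply Lemma \ref{annulus} to them. Its first two terms contribute at most $C\mu M$ in total. Its third term contributes at most $CM$ on each of the $O(\mu)$ rays.

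The quiet intervals meeting $J$ form at most $CM$ runs of consecutive intervals. Each run can be extended by $3\Lambda$ on both sides, inside its annulus, without meeting a circle on which $\Omega_r$ has a zero. By Lemmas \ref{monodromy}, \ref{slope} and \ref{euler}, a run contributes at most $2\pi\mu$.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{main}]
Enlarge the triangle slightly so that it is nondegenerate and $I$ has no zero on its boundary. By the argument principle, it suffices to bound the variation on each side. After an affine change of $H$, this side is a real interval $J$. Approximate $H$ by generic polynomials of degree $n$. The corresponding integrals converge to $I$ uniformly near $J$. Since $I$ has no zero on $J$, their variations converge to $\Var_JI$, and Theorem \ref{variation} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{planar}]
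The first assertion is the case of a segment. By the Poincar\'e--Bendixson theorem and maximality, the inner boundary of a period annulus contains a critical point of $H$. The inner boundaries of two different annuli are separated by a regular oval. So the number of annuli is at most the number of components of the real critical set, which is at most $2n^2$ by \cite{Mi}.
\end{proof}

\section{Examples}

\subsection{An oscillating branch point}
Let $\varphi(x)=x/(1+x)^2$. For an integer $s\ge1$, and for $Q\ge2$ and $\varepsilon>0$, we put
$$b(x)=1+\varepsilon\sum_{j=1}^s\varphi(x/Q^j),\qquad\beta(x)=\prod_{j=1}^s(x+Q^j)^2,\qquad\alpha(x)=x\,b(x)\beta(x).$$
Then $\alpha$ and $\beta$ are real polynomials of degree at most $2s+1$. For $\tau>0$ let $P_\tau=\alpha^2+\tau^2\beta^2$.

On $|\arg x|\le3\pi/4$ we have $|b-1|+|xb'|=O(\varepsilon)$, uniformly in $s$ and $Q$. In this sector the roots of $P_\tau$ are the solutions of $xb(x)=\pm i\tau$. For small $\varepsilon$, Rouch\'e's theorem shows that there are exactly two of them, $x_\tau=i\tau(1+O(\varepsilon))$ and $\bar x_\tau$, and that they are simple. Moreover
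$$\arg x_\tau=\frac\pi2-\varepsilon\sum_j\Im\varphi(i\tau/Q^j)+O(\varepsilon^2).$$
At $\tau=Q^j/2$ and $\tau=2Q^j$, the $j$-th term of the sum equals $6/25$ and $-6/25$ respectively. The other terms add up to $O(1/Q)$. So we can fix $Q$ large and $\varepsilon$ small, independently of $s$, such that $|\arg x_\tau-\pi/2|\le\pi/8$ and
\begin{equation}\label{zigzag}
\arg x_{2Q^j}-\arg x_{Q^j/2}\ge\varepsilon/4\qquad(1\le j\le s).
\end{equation}

\begin{lemma}\label{oscillation}
Let $e=(d-1)/2$, let $N\ge Cs$ be an integer, and put
$$\Phi(\tau)=\int_0^{x_\tau}x^NP_\tau(x)^e\,\dd x,$$
where the path is straight and $P_\tau(0)^e>0$. Then $\Im\Phi$ changes sign at least $csN$ times on $[Q/2,2Q^s]$.
\end{lemma}

\begin{proof}
Write $P_\tau=(1-x/x_\tau)g$. The polynomial $g$ has degree $4s+1$ and no root in $|\arg x-\pi/2|\le\pi/4$. Hence $|xg'/g|\le Cs$ on the path. The argument of $g(x_\tau)$, continued from $0$, is $O(s)$ and continuous in $\tau$. We have
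$$\Phi(\tau)=x_\tau^{N+1}g(x_\tau)^e\int_0^1u^N(1-u)^e\Big(\frac{g(ux_\tau)}{g(x_\tau)}\Big)^e\dd u .$$
The last factor of the integrand is within $u^{-K}-1$ of $1$, for some integer $K=O(s)$. Relative to the beta integral $\int_0^1u^N(1-u)^e\dd u$, the resulting error is at most
$$\prod_{j=N-K+1}^N\Big(1+\frac{e+1}j\Big)-1,$$
which is less than $1$ when $N/s$ is large. So the integral has positive real part, and a continuous argument of $\Phi$ is $(N+1)\arg x_\tau+O(s)$. By \eqref{zigzag}, when $N/s$ is large it increases by at least $\varepsilon N/8$ on each of the $s$ disjoint intervals $[Q^j/2,2Q^j]$.
\end{proof}

To realize $\Im\Phi$ as an Abelian integral, take coordinates $(x,z_2,\dots,z_d)$. Put $\eta_2=\beta^2z_2-\alpha$ and $\eta_j=\beta z_j$ for $j\ge3$, and define
\begin{equation}\label{model}
H_0=\beta^2z_2^2-2\alpha z_2+z_3^2+\dots+z_d^2,\qquad\omega_0=x^N\eta_2\,\dd x\wedge\dd\eta_3\wedge\dots\wedge\dd\eta_d .
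\end{equation}
Where $\beta\ne0$, the level $\{H_0=\tau^2\}$ has equation $\sum\eta_j^2=P_\tau(x)$. Let $x$ run along the broken line from $\bar x_\tau$ through $0$ to $x_\tau$, and let $\eta$ run over $\sqrt{P_\tau(x)}$ times the real unit sphere of $\R^{d-1}$. We obtain a $(d-1)$-sphere $\gamma(\tau^2)$ which depends continuously on $\tau$. It avoids the critical points of $H_0$ because the two roots are simple. Integrating first in $\eta$, we find that $\int_{\gamma(\tau^2)}\omega_0$ is a nonzero constant times $\Im\Phi(\tau)$.

\subsection{Lowering the degrees}

\begin{proof}[Proof of the lower bound in Theorem \ref{main}]
Let $p=[c_0n]$, where $c_0$ is small in terms of $d$.

If $p<2$, then $n$ is bounded. Take $H=\sum x_j^2$ and $\omega=\psi(H)\,x_1\,\dd x_2\wedge\dots\wedge\dd x_d$ on real spheres, where $\psi$ has degree $[(m-1)/2]$ and positive roots. This gives at least $m/4$ zeros, which is enough.

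Otherwise we put
$$s=[p^d/4],\qquad q=[m/2],\qquad N=p^{d-1}q .$$
Since $m\ge n$, Lemma \ref{oscillation} applies if $c_0$ is small. The degrees of $\alpha$ and $\beta$ are less than $p^d$. Writing exponents in base $p$, we find polynomials $\tilde\alpha,\tilde\beta$ in $x_1,\dots,x_d$, of degree at most $dp$, which restrict to $\alpha,\beta$ on the curve $x_j=x^{p^{j-1}}$.

For $\lambda\ne0$, the functions
$$x=x_1,\qquad z_j=(x_j-x_{j-1}^p)/\lambda\quad(2\le j\le d)$$
are polynomial coordinates on $\C^d$. Define $H_\lambda$ and $\omega_\lambda$ by the formulas for $H_0$ and $\omega_0$, with $\alpha,\beta,x^N$ replaced by $\tilde\alpha,\tilde\beta,x_d^{\,q}$. In the variables $x_1,\dots,x_d$ we have, for $c_0$ small,
$$\deg H_\lambda\le3dp\le n,\qquad\deg\omega_\lambda\le q+3d^2p\le m .$$
In the variables $(x,z)$, the pair $(H_\lambda,\omega_\lambda)$ converges to \eqref{model} as $\lambda\to0$.

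Choose a thin triangle which contains $[Q^2/4,4Q^{2s}]$ in its interior and over which the family $\gamma$ extends. For small $\lambda$, Hurwitz's theorem and Lemma \ref{oscillation} give at least $csN\ge c\,n^{2d-1}m$ zeros in this triangle.
\end{proof}

\end{document}
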